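# Ruelle resonances of Sinai billiards without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thomine proved that, on abelian covers of a fixed finite-horizon Sinai billiard, the Ruelle resonances near the unit circle are real and their number is comparable to the degree of the cover. We remove the covering hypothesis. For every table with given local geometric bounds, the resonances in a fixed annulus are real and semisimple. At every scale, their counting function is comparable to that of the Laplacian of the underlying torus. The same estimates show that every planar finite-horizon Lorentz gas with bounded geometry is recurrent.

## 1. Introduction

### 1.1 Setting

Fix $\kappa\in(0,1)$. A *$\kappa$-table* is a family of compact convex scatterers $O_i\subset\mathbb R^2$ such that:

- each $\partial O_i$ is $C^3$, its curvature lies in $[\kappa,1/\kappa]$, and the derivative of its curvature is bounded by $1/\kappa$;
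- distinct scatterers are at distance at least $\kappa$;
- every segment of length $1/\kappa$ meets the interior of a scatterer.

Let $\Gamma$ be either a lattice of translations preserving the table, or $\{0\}$. We consider the billiard in $\mathbb R^2/\Gamma$ and index its scatterers by $I$. Every finite-horizon Sinai billiard arises in this way for some $\kappa$, and its covers have the same $\kappa$.

The collision map $T$ acts on $M=\bigsqcup_{i\in I}M_i$, where $M_i=\partial O_i\times[-\pi/2,\pi/2]$. It preserves $d\mu=\cos\varphi\,dr\,d\varphi$, which we do not normalize. When $\Gamma$ is a lattice, the transfer operator $Ph=h\circ T^{-1}$ is quasi-compact on the Demers–Zhang space $\mathcal B$ (§2.3). Its eigenvalues outside the essential spectral radius are the *Ruelle resonances*.

Unless stated otherwise, constants depend only on $\kappa$ and on their subscripts. This includes the constants implicit in $\asymp$.

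### 1.2 Previous results

Thomine [Th, Theorem 1.1] fixes one table on $\mathbb R^2/\mathbb Z^2$ and considers its covers $\mathbb R^2/\Gamma$ with $\Gamma\subset\mathbb Z^2$. He finds $\delta>0$ such that, for all these covers, the spectrum lies in $\overline B(0,1-\delta)\cup[1-\delta,1]$, and the number of resonances in $[1-\delta,1]$ is comparable to $[\mathbb Z^2:\Gamma]$. He also describes the limiting density near $1$ for two sequences of covers.

His proof decomposes $P$ over the characters of the deck group. Related results for geodesic flows [JNS, So, Mo] also concern covers of a fixed system. The uniform estimates of [DZ2, DL] concern families of billiards with a fixed number of scatterers. The perturbation theory of [DZ2] carries the existence of Thomine's resonances over to small deformations of a given cover. I know of no result on their reality or number for general large tables.

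For $\Gamma=\{0\}$, recurrence is known for periodic tables [Co, Sc], for their finite modifications [L1], and for topologically typical tables [L2]. Lenci's work raises the question whether it always holds. Recurrence is a hypothesis in his ergodicity theorem [L1], and it is still a hypothesis in the 2026 K-mixing theorem of Canestrari and Lenci [CL].

### 1.3 New results

For a lattice $\Gamma$, let $N=|I|$ be the number of scatterers and $L$ the diameter of $\mathbb R^2/\Gamma$. The Laplacian of this torus has counting function
$$n_\Gamma(t)=\#\{\omega\in\Gamma^*:4\pi^2|\omega|^2\le t\}.$$

**Theorem A.** *There are $\delta,C>0$, depending only on $\kappa$, such that the following holds for every $\kappa$-table on every torus $\mathbb R^2/\Gamma$.*

1. *The spectrum of $P$ in $\{|z|\ge1-\delta\}$ consists of finitely many semisimple eigenvalues, all in $[1-\delta,1]$.*
2. *For every $0<t\le\delta$, the number $n_P(t)$ of resonances in $[1-t,1]$, counted with multiplicity, satisfies*
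$$n_\Gamma(t/C)\le n_P(t)\le n_\Gamma(Ct).$$
*In particular, $n_P(t)\asymp 1+L\sqrt t+Nt$.*

Since $L\le CN$, Thomine's theorem follows by taking $t=\delta$ and restricting to covers of one table. Theorem A allows all $N$ scatterers to have unrelated shapes and positions. It has the following consequences.

- Every $\kappa$-table with sufficiently many scatterers has nontrivial resonances, and its spectral gap is $\asymp L^{-2}$.
- On a square torus, the resonances $1=\lambda_0>\lambda_1\ge\cdots$ in $[1-\delta,1]$ satisfy $1-\lambda_k\asymp k/N$.

**Theorem B.** *Every $\kappa$-table in the plane is recurrent: almost every orbit returns infinitely often to its initial scatterer. Equivalently, $T$ is conservative.*

### 1.4 Method

Let $\Pi$ be the averaging operator on each $M_i$, and put
$$A=(1-\Pi)P.$$
The main step is to show that $A^n$ decays exponentially, uniformly over all tables (§4). A Schur complement, as in the Feshbach and Mori–Zwanzig projection methods, then reduces $P$ to a matrix function indexed by the scatterers. Time reversal, which Thomine also uses to prove reality, makes this matrix symmetric. We compare it with a graph Laplacian (§5).

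Both steps rest on a version of the Hopf–Sinai local ergodicity argument that is uniform over all tables (§3). That version is proved by contradiction, so our constants are not explicit.

## 2. Preliminaries

### 2.1 The graph of scatterers

Each scatterer contains a disc of radius $\kappa$ and has diameter at most $2/\kappa$. Join $i,j\in I$ by an edge if they have lifts at distance at most $1/\kappa$, and let $d$ be the graph distance. One collision moves a point by at most one edge. A ball of radius $n$ has at most $C(n+1)^2$ vertices. Following a segment shows that scatterers at Euclidean distance $R$ are at graph distance at most $C(1+R)$.

Let $e_i=\mathbf 1_{M_i}$. Let $V\subset L^2(\mu)$ be the space of functions $f=\sum f_ie_i$, so that $\Pi$ is the orthogonal projection onto $V$. For $f\in V$, put
$$\mathcal E(f)=\sum_{\text{edges }ij}|f_i-f_j|^2\le C\|f\|_2^2 .$$
Let $\mathcal C$ be the space of $C^1$ functions supported on finitely many $M_i$. Besides the $L^2(\mu)$ norm $\|\cdot\|_2$, we use
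$$\|v\|_{\mathcal C}^2=\sum_i\|v\|_{C^1(M_i)}^2,\qquad \|h\|_*^2=\sum_i\|h\|_{L^1(M_i)}^2 .$$
We have $\|h\|_*\le C\|h\|_2$ and $|\langle h,v\rangle|\le\|h\|_*\|v\|_{\mathcal C}$. The operator $A$ is a contraction of $L^2$ and is bounded for $\|\cdot\|_*$.

### 2.2 Invariant manifolds

We use the following standard facts [CM, Chapters 4 and 5]. Their unstable versions follow by applying the time reversal $\iota(r,\varphi)=(r,-\varphi)$, which satisfies $\iota T\iota=T^{-1}$.

**(F1)** Stable curves have slope in a fixed cone $-C\le d\varphi/dr\le-c$. The map $T^{-n}$ sends them to unions of stable curves and expands them by at least $c\Lambda^n$, where $\Lambda>1$. Let $\mathcal S_{\pm n}=\bigcup_{k=0}^nT^{\mp k}\partial M$. In each $M_i$, the set $\mathcal S_n\setminus\partial M$ consists of at most $C_n$ stable curves.

**(F2)** Almost every $x$ has a maximal stable manifold $W^s(x)$, and $TW^s(x)\subset W^s(Tx)$. The distance along $W^s(x)$ from $x$ to the nearer endpoint satisfies [CM, §4.12]
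$$r^s(x)\ge c\inf_{k\ge1}\Lambda^k\operatorname{dist}(T^kx,\mathcal S_{-1}).$$

**(F3)** For a large integer $k_1$, let $\mathbb S$ be the union of the lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_1$. Cutting the stable manifolds along $\bigcup_{n\ge0}T^{-n}\mathbb S$ gives a measurable partition into stable *H-manifolds*. The conditional measures of $\mu$ on them have densities in $[C_{k_1}^{-1},C_{k_1}]$ with respect to normalized arclength. Holonomy along them, between unstable curves of bounded curvature that do not cross $\mathbb S$, has Jacobian in $[C_{k_1}^{-1},C_{k_1}]$. See [CM, §§5.6 and 5.8].

Let $H^s$ and $H^u$ be the closed subspaces of $L^2$ consisting of functions constant on stable and unstable manifolds, respectively. Write $\Delta_s(h)$ and $\Delta_u(h)$ for the $L^2$ distances from $h$ to these subspaces. Both subspaces contain $V$. Moreover, $P$ and $A$ preserve $H^u$, while $P^{-1}$ and the $L^2$ adjoint $A^*=P^{-1}(1-\Pi)$ preserve $H^s$.

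For $v\in\mathcal C$,
$$\Delta_u(A^kv)+\Delta_s(A^{*k}v)\le C\Lambda^{-k}\|v\|_{\mathcal C}.\tag{1}$$
Indeed, $A^kv-P^kv\in H^u$ by induction. The oscillation of $P^kv$ on $W^u(x)$ is at most $C\Lambda^{-k}\|v\|_{C^1(M_i)}$, where $T^{-k}x\in M_i$. Squaring and integrating gives the first bound. The second is proved in the same way.

### 2.3 The Banach space

We use the norms of [DZ1, DZ2], with densities taken with respect to $\mu$ as in [DPZ, §3]. Admissible curves are short stable curves of bounded curvature, each contained in one strip of a fixed family of homogeneity strips. They are graphs $\varphi_W$ over intervals $I_W$.

Fix the exponents $0<q<p\le1/3$ and $0<\beta\le\alpha$ as in these references. Taking suprema over admissible curves in $M_i$, set
$$|h|_{w,i}=\sup_{W,\ |\psi|_{C^p(W)}\le1}\Big|\int_Wh\psi\Big|,\qquad \|h\|_{s,i}=\sup_{W,\ |\psi|_{C^q(W)}\le|W|^{-\alpha}}\Big|\int_Wh\psi\Big|,$$
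$$\|h\|_{u,i}=\sup\ \eta^{-\beta}\Big|\int_{W_1}h\psi_1-\int_{W_2}h\psi_2\Big|.$$
In the last supremum, $\eta$ is small and the two curves lie in the same strip, with
$$|I_{W_1}\triangle I_{W_2}|+|\varphi_{W_1}-\varphi_{W_2}|_{C^1(I_{W_1}\cap I_{W_2})}\le\eta .$$
The test functions have $C^p$ norm at most $1$ and agree, as functions of $r$, on the common interval. (Some versions only require them to be $\eta$-close. This makes no difference below.)

Let $\mathcal B_i$ be the completion of $C^1(M_i)$ for $\|h\|_i=\|h\|_{s,i}+c\|h\|_{u,i}$. We use the following results of Demers and Zhang.

**(B1)** We have $|\int_{M_i}h\,d\mu|\le C|h|_{w,i}$, $\ |h|_{w,i}\le C\|h\|_i$, and $\|h\|_i\le C\|h\|_{C^1(M_i)}$. The unit ball of $\mathcal B_i$ is totally bounded for $|\cdot|_{w,i}$.

**(B2)** Functions in $\mathcal D=\operatorname{span}\bigcup_{n\ge0}P^n\mathcal C$ restrict to elements of $\mathcal B_i$, with norms given by the formulas above. There is $\sigma<1$ such that
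$$\sup_i|P^nh|_{w,i}\le C\sup_i|h|_{w,i},\qquad \sup_i\|P^nh\|_i\le C\sigma^n\sup_i\|h\|_i+C\sup_i|h|_{w,i}.$$

*Uniformity of the cited estimates.* The references work on a fixed torus. The constants in (B2) are determined by the hyperbolicity, curvature, distortion and one-step expansion bounds [DZ2, Theorem 2.2 and §4]. These bounds depend only on $\kappa$ [DZ2, Theorem 2.7]. The proofs of (B2), (F2) and (F3) follow the iterates of one curve or of two nearby curves, and use neither periodicity nor the number of scatterers. In (F1), the count is uniform because boundedly many scatterers are visible from each one, and a stable curve crosses $\mathcal S_{-1}$ boundedly many times. This locality is also used in [Th, §2.2] and, for infinite tables, in [L1]. We use no mixing estimate from the literature.

Let $\mathcal B$ be the $\ell^2$ sum of the $\mathcal B_i$, with
$$\|h\|^2=\sum_i\|h\|_i^2,\qquad |h|_w^2=\sum_i|h|_{w,i}^2 .$$
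For finite $I$, this is the Demers–Zhang space with an equivalent norm, so the spectrum of $P$ is unchanged. The subspace $\mathcal D$ is dense and $A$-invariant. All our norms are uniformly equivalent on $V$, and $\|\Pi h\|\le C|h|_w$.

The restriction of $P^nh$ to $M_i$ depends only on $h$ over the graph ball of radius $n$ about $i$. Applying (B2) to that part of $h$ and summing over $i$ gives
$$|P^nh|_w\le C(n+1)|h|_w,\qquad\|P^nh\|\le C(n+1)(\sigma^n\|h\|+|h|_w).\tag{2}$$
Since $A^n=P^n-\sum_{k=1}^nA^{n-k}\Pi P^k$, it follows that
$$\|A^nh\|\le C(n+1)\sigma^n\|h\|+C_n|h|_w.\tag{3}$$

**Lemma 1.** *Let $\varepsilon>0$ and $h\in\mathcal D$.*

*(a) We have $|h|_w\le\varepsilon\|h\|+C_\varepsilon\|h\|_2$.*

*(b) We can write $h=v+h'$ with $v\in\mathcal C$ and*
$$\|v\|_{\mathcal C}\le C_\varepsilon\|h\|,\qquad \|h'\|\le C\|h\|,\qquad |h'|_w\le\varepsilon\|h\|.$$

*Proof.* It suffices to work on one $M_i$.

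(a) Let $|\psi|_{C^p(W)}\le1$. If $|W|\le\rho$, then $|\int_Wh\psi|\le C\rho^\alpha\|h\|_i$. Otherwise $\cos\varphi\ge c_\rho$ on $W$, because $W$ lies in one homogeneity strip.

In the second case, extend $\psi$ as a Hölder function of $r$. The translates $W+(s,0)$, for $0<s<\eta\ll\rho$, are admissible and $C\eta$-close to $W$. Averaging over $s$ gives
$$\Big|\int_Wh\psi\Big|\le C\eta^\beta\|h\|_i+C_{\rho,\eta}\|h\|_{L^1(M_i)}.$$
Choose $\rho$ small and then $\eta$ small.

(b) By density we may assume that $h$ is $C^1$. On one fixed reference cylinder, (B1) gives a finite weak $\varepsilon$-net of the strong unit ball, consisting of $C^1$ functions in that ball. This proves the claim on the reference cylinder.

Every $M_i$ has circumference in $[2\pi\kappa,2\pi/\kappa]$. Split $h$ into boundedly many pieces $\chi_l(r)h$, using uniformly smooth cutoffs supported in arcs of length $\kappa$. Such cutoffs are bounded multipliers for both norms, since they can be absorbed into the test functions. The norms are local and invariant under translation in $r$. We can therefore move each piece to the reference cylinder and approximate it there. Multiply each approximation by a cutoff equal to $1$ on $\operatorname{supp}\chi_l$ and supported in an arc of length $2\kappa$, move it back, and sum. ∎

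## 3. A uniform Hopf argument

Let $Z^s(\rho)$ be the set of points whose stable H-manifold does not extend a length $\rho$ on both sides. Define $Z^u(\rho)$ similarly.

**Lemma 2.** *Let $\varepsilon>0$. If $k_1$ is large enough and $\rho$ is small enough, in terms of $\varepsilon$ and $\kappa$, then $Z^s(\rho)\cap M_i$ is covered by a set of measure at most $\varepsilon\rho$ together with the $\rho$-neighbourhoods of at most $C_\varepsilon$ stable curves.*

*Proof.* Fix $n$ and a large constant $C_1$. Suppose that $\operatorname{dist}(x,\mathcal S_n)>\rho$ and
$$\operatorname{dist}(T^kx,\mathcal S_{-1})>C_1\rho\Lambda^{-k}\quad(k>n),\qquad \operatorname{dist}(T^kx,\mathbb S)>C_1\rho\Lambda^{-k}\quad(k\ge0).$$
By (F2), $r^s(T^nx)\ge cC_1\rho\Lambda^{-n}$. Consider the smooth component of $T^{-n}W^s(T^nx)$ through $x$. Each of its ends lies on $\mathcal S_n$ or corresponds to an end of $W^s(T^nx)$. Hence $r^s(x)\ge\rho$. The $k$-th image of the arc of radius $\rho$ about $x$ has length at most $C\rho\Lambda^{-k}$, so it misses $\mathbb S$. Thus $x\notin Z^s(\rho)$.

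In each $M_j$, the $t$-neighbourhoods of $\partial M$, $\mathcal S_{-1}$ and $\mathbb S$ have measures at most $Ct^2$, $Ct$ and $C(t^2+t\sum_{k\ge k_1}k^{-2})$, respectively. Also, $T^kM_i$ meets at most $C(k+1)^2$ components. By invariance of $\mu$, the points of $M_i$ that violate a displayed condition, or lie within $\rho$ of $\partial M$, have total measure at most
$$C\rho\Big(\sum_{k>n}k^2\Lambda^{-k}+k_1^{-1}+\rho\Big).$$
Choose $n$ large and apply (F1) to $\mathcal S_n$. ∎

**Proposition 3.** *For every $\varepsilon>0$ and $h\in L^2$,*
$$\|h-\Pi h\|_*\le\varepsilon\|h\|_2+C_\varepsilon\big(\Delta_s(h)+\Delta_u(h)\big).$$
*In particular, $H^s\cap H^u=V$.*

*Proof.* We first treat indicator functions. Take a sequence of $\kappa$-tables and a component $M^{(j)}$ of the phase space of each. Let $a_j^s$ and $a_j^u$ be indicator functions on $M^{(j)}$, constant on stable and unstable manifolds respectively, with $\|a_j^s-a_j^u\|_{L^1}\to0$. We claim that
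$$\int a_j^s\,d\mu\cdot\int(1-a_j^s)\,d\mu\longrightarrow0.\tag{4}$$

Lift the functions to the strip $\Omega=\mathbb R\times(-\pi/2,\pi/2)$. Their periods are bounded above and below. It suffices to show that every weak-$*$ limit point $a$ of $(a_j^s)$ is identically $0$ or identically $1$. Pass to a subsequence converging to $a$.

In Steps 1 and 2 we work in compact subsets of $\Omega$, where $\mu$ is comparable to Lebesgue measure. Constants may depend on these subsets, but not on $j$ or $\rho$.

*Step 1: $a$ is the indicator of a set of locally finite perimeter.* Fix a compact set $\Omega'\subset\Omega$. Choose $k_1$ so that Lemma 2 applies with $\varepsilon=1$ and $\mathbb S$ misses a neighbourhood of $\Omega'$. Let $B=B(p,\rho)$ with $p\in\Omega'$, and put $Z_j=Z_j^s(K\rho)\cup Z_j^u(K\rho)$.

If the constant $K$ is large, then for $x,y\in B\setminus Z_j$ the stable H-manifold of $x$ meets the unstable H-manifold of $y$ at a point $[x,y]$. Therefore
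$$|a_j^s(x)-a_j^u(y)|=|a_j^s-a_j^u|([x,y]).$$
Fix $y$ and foliate $B$ by parallel unstable segments. By the holonomy bound in (F3), the integral of the right side in $x$ is at most $C$ times the integral of $|a_j^s-a_j^u|$ over the unstable H-manifold of $y$. By the density bound in (F3), integrating next in $y$ gives at most $C\|a_j^s-a_j^u\|_{L^1}$. Hence, as $j\to\infty$ and uniformly in $p$,
$$\int_B\int_B|a_j^s(x)-a_j^s(y)|\,dx\,dy\le C\rho^2\operatorname{Leb}(B\cap Z_j)+o(1).\tag{5}$$

Let $\chi_\rho$ be a standard mollifier supported in $B(0,\rho)$, and put $b=\chi_\rho*a_j^s$. Both $\rho|\nabla b(p)|$ and $b(p)(1-b(p))$ are at most $C\rho^{-4}$ times the left side of (5). Integrate over $p\in\Omega'$, use the bound $\mu(Z_j)\le C\rho$ on $M^{(j)}$ from Lemma 2, and let $j\to\infty$. With $a_\rho=\chi_\rho*a$, we get
$$\int_{\Omega'}\big(\rho|\nabla a_\rho|+a_\rho(1-a_\rho)\big)\le C\rho .$$
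Letting $\rho\to0$ shows that $a=\mathbf 1_E$, where $E$ has locally finite perimeter. Since the weak limit is an indicator, both $a_j^s$ and $a_j^u$ converge to it in $L^1_{\rm loc}$.

*Step 2: $E$ is trivial.* Suppose not. Since $\Omega$ is connected, $E$ has positive perimeter. De Giorgi's structure theorem [EG, §5.7] gives a compact $C^1$ arc $\gamma\subset\Omega$ and a subset $\gamma'\subset\gamma$ of positive length such that
$$\operatorname{Leb}\big((E\triangle H_p)\cap B(p,\rho)\big)=o(\rho^2)\qquad(p\in\gamma').\tag{6}$$
Here $H_p$ is a half-plane bounded by the tangent to $\gamma$ at $p$.

No direction belongs to both closed cones. After shortening $\gamma$, and exchanging the roles of stable and unstable if necessary, we may assume that all tangents and chords of $\gamma$ make an angle at least $\alpha_0>0$ with the stable cone. Now put $K=1+1/\sin\alpha_0$.

Apply Lemma 2 with a small $\varepsilon$. By transversality, the $\rho$-neighbourhood of $\gamma$ meets the $K\rho$-neighbourhood of any stable curve in area $O(\rho^2)$. Fubini's theorem gives
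$$\int_\gamma\rho^{-2}\operatorname{Leb}\big(Z^s_j(K\rho)\cap B(p,\rho)\big)\,ds(p)\le C\varepsilon+C_\varepsilon\rho,$$
where $C$ does not depend on $\varepsilon$ or $k_1$. Fix $\varepsilon$ so that $C\varepsilon$ is less than the length of $\gamma'$, and fix a corresponding $k_1$. Apply Fatou's lemma in $j$, and then along a sequence $\rho\to0$. We obtain $p\in\gamma'$ with the following property: for arbitrarily small $\rho$, there are infinitely many $j$ for which
$$Y_j=B(p,\rho)\setminus Z_j^s(K\rho)$$
has area at least $\rho^2$.

Let $F_j$ be the subset of $B(p,(K+1)\rho)$ on which $a_j^s\ne\mathbf 1_{H_p}$. Let $W$ be a stable H-manifold meeting $Y_j$. Inside this ball, $W$ contains an arc of length $\rho$ on each side of $\partial H_p$. Since $a_j^s$ is constant on $W$,
$$|W\cap F_j|\ge\rho\ge c|W\cap Y_j|.$$
The density bound in (F3) now gives $\operatorname{Leb}(F_j)\ge c_{k_1}\rho^2$. Letting $j\to\infty$ and then $\rho\to0$ contradicts (6). This proves (4).

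*Step 3: general functions.* It suffices to prove the inequality for real functions on a single component, and then to sum squares. If it fails for some $\varepsilon$, there are functions $h_j$ on components $M^{(j)}$ with $\|h_j\|_2=1$ and $\|h_j-\Pi h_j\|_{L^1}\ge\varepsilon$, whose projections $h_j^s\in H^s$ and $h_j^u\in H^u$ differ from $h_j$ by $o(1)$ in $L^2$. Then
$$\int_{\mathbb R}\|\mathbf 1_{h_j^s>t}-\mathbf 1_{h_j^u>t}\|_{L^1}\,dt=\|h_j^s-h_j^u\|_{L^1}\to0.$$
Along a subsequence, (4) therefore applies to these level sets for almost every $t$. Consequently
$$\iint|h_j^s(x)-h_j^s(y)|\,d\mu\,d\mu=2\int_{\mathbb R}\mu(h_j^s>t)\,\mu(h_j^s\le t)\,dt\to0,$$
by dominated convergence with the bound $C\min(1,t^{-2})$. This contradicts $\|h_j-\Pi h_j\|_{L^1}\ge\varepsilon$. ∎

## 4. Uniform exponential decay of $A^n$

Write $m_n(S)=\frac1n\sum_{k=0}^{n-1}S^k$. The next lemma is a square-function form of the mean ergodic theorem, in the spirit of [JOR].

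**Lemma 4.** *Let $S$ be a contraction of a Hilbert space, $x$ a vector, and $J\ge1$ an integer. There is $n\in[2^J,4^J]$ such that*
$$\|m_n(S)x-m_n(S^*)x\|^2\le\frac CJ\|x\|^2,\qquad\|m_n(S)x\|^2\le|\langle m_n(S)x,x\rangle|+\frac CJ\|x\|^2 .$$

*Proof.* By Sz.-Nagy's dilation theorem, $S^k$ and $S^{*k}$ are compressions of $U^k$ and $U^{-k}$ for some unitary $U$. It therefore suffices to treat $U$. For $0<|s|\le\pi$, the number $m_n=m_n(e^{is})$ satisfies
$$|m_n-\overline{m_n}|^2+\big||m_n|^2-m_n\big|\le C\min\big(n|s|,(n|s|)^{-1}\big).$$
The left side vanishes at $s=0$. The sum of the right side over $n=2,4,8,\dots$ is bounded uniformly in $s$. Integrate against the spectral measure of $x$, and choose the best of the $J$ values $n=2^{J+1},\dots,2^{2J}$. ∎

**Proposition 5.** *There is $\theta<1$, depending only on $\kappa$, such that $\|A^n\|_{\mathcal B\to\mathcal B}\le C\theta^n$.*

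*Proof. Step 1: $A$ is power bounded.* By (3) and Lemma 1(a), there is $n_0$ such that $\|A^{n_0}h\|\le\frac12\|h\|+C\|h\|_2$ on $\mathcal D$. Since $A$ contracts $L^2$, iteration gives $\theta_0<1$ with
$$\|A^nh\|\le C\theta_0^n\|h\|+C\|h\|_2\qquad(h\in\mathcal D).\tag{7}$$
By (3) and Lemma 1(b), for each $\varepsilon>0$ there is $n_\varepsilon\ge1$ such that every $h\in\mathcal D$ with $\|h\|\le1$ splits as
$$h=v+h',\qquad\|v\|_{\mathcal C}\le C_\varepsilon,\qquad\|A^{n_\varepsilon}h'\|\le\varepsilon.\tag{8}$$
Take $\varepsilon=1/2$ and apply (7) to $v$. This gives $\|A^{n+n_\varepsilon}\|\le C+\frac12\|A^n\|$ for all $n$. Hence $\sup_n\|A^n\|\le C$.

*Step 2: averages tend to zero in $L^2$.* Let $|\zeta|=1$ and $S=A/\zeta$. We claim that
$$\|m_\ell(S)v\|_2\le\omega_\ell\|v\|_{\mathcal C},\tag{9}$$
for a sequence $\omega_\ell\to0$ that depends only on $\kappa$.

Let $\|v\|_{\mathcal C}\le1$. Take $n\in[2^J,4^J]$ from Lemma 4 and put $a=m_n(S)v$. By (1) and Lemma 4,
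$$\Delta_u(a)\le C/n,\qquad\Delta_s(a)\le C/n+CJ^{-1/2}.$$
Also $\Pi a=\Pi v/n$, because $\Pi A=0$. Proposition 3 gives $\|a\|_*\le C\varepsilon+C_\varepsilon J^{-1/2}$. The second inequality of Lemma 4 gives $\|a\|_2^2\le\|a\|_*+C/J$. Thus $\|a\|_2\to0$ uniformly as $J\to\infty$.

Finally, $m_\ell(S)(1-m_n(S))$ has norm at most $2n/\ell$ on $L^2$. Therefore $\|m_\ell(S)v\|_2\le\|a\|_2+C4^J/\ell$, which proves (9).

*Step 3: averages are small on $\mathcal B$.* By Step 1, $\|(1-S^k)m_\ell(S)\|\le Ck/\ell$. Split $h$ as in (8) and let $k\ge n_\varepsilon$. By (7) and (9),
$$\begin{aligned}\|m_\ell(S)h\|&\le Ck/\ell+\|m_\ell(S)S^kh'\|+\|S^km_\ell(S)v\|\\&\le Ck/\ell+C\varepsilon+C_\varepsilon(\theta_0^k+\omega_\ell).\end{aligned}$$
Choosing $\varepsilon$, then $k$, then $\ell$, we obtain $\|m_\ell(S)\|\le1/2$ with $\ell$ depending only on $\kappa$.

Write $1-m_\ell(S)=(1-S)Q_\ell(S)$, where $Q_\ell$ is a polynomial. The left side is invertible, so $\|(\zeta-A)^{-1}\|\le2\|Q_\ell(S)\|\le C$ for all $|\zeta|=1$. By a Neumann series, the resolvent exists and is uniformly bounded on an annulus $\theta\le|z|\le1$. By Step 1 there is no spectrum in $|z|>1$. Cauchy's formula on $|z|=\theta$ completes the proof. ∎

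## 5. Reduction to a Laplacian on the scatterers

For $|z|>\theta$, let $R(z)=(z-A)^{-1}$. Define operators on $V$ by
$$K_n=\Pi PA^n|_V,\qquad\Theta(z)=\sum_{n\ge0}z^{-n}K_n,\qquad D(z)=1-\Theta(z).$$
The series converges because $\|K_n\|\le C\theta^n$ by Proposition 5.

We have $z-P=(1-\Pi PR(z))(z-A)$. The operator $\Pi PR(z)$ maps $\mathcal B$ into $V$ and equals $\Theta(z)/z$ on $V$. Consequently
$$\ker(z-P)=R(z)\ker(z-\Theta(z)).\tag{10}$$
If $z-\Theta(z)$ is invertible, then so is $z-P$, and
$$(z-P)^{-1}=R(z)+zR(z)(z-\Theta(z))^{-1}\Pi PR(z).\tag{11}$$
Since $\Pi R(z)=\Pi/z$, this also gives
$$\Pi(z-P)^{-1}|_V=(z-\Theta(z))^{-1}.\tag{12}$$

Put $\theta_1=(1+\theta)/2$.

**Lemma 6.** *For $|z|\ge\theta_1$ and $f,g\in V$,*
$$|\langle D(z)f,g\rangle|+|\langle D'(z)f,g\rangle|\le C\,\mathcal E(f)^{1/2}\mathcal E(g)^{1/2},$$
$$|\operatorname{Im}\langle D(z)f,f\rangle|\le C\,|\operatorname{Im}z|\,\mathcal E(f).$$
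*For real $z$, the operator $D(z)$ is self-adjoint.*

*Proof.* Composition with $\iota$ fixes $V$ pointwise, commutes with $\Pi$, and conjugates $P$ to $P^{-1}$. Therefore, on $V$,
$$K_n=\Pi P\big((1-\Pi)P\big)^n=\Pi P^{-1}\big((1-\Pi)P^{-1}\big)^n=K_n^*.$$
Write $D(z)=\sum z^{-n}D_n$, where $D_0=1-K_0$ and $D_n=-K_n$ for $n\ge1$. The entries $b_n(i,j)=\langle D_ne_j,e_i\rangle$ are real, symmetric, and bounded by $C\theta^n$. They vanish when $d(i,j)>n+1$. Their row sums vanish, because $P1=1$ and $A1=0$; these identities are local, so they also apply to infinite tables. Hence
$$\langle D_nf,g\rangle=-\frac12\sum_{i,j}b_n(i,j)(f_i-f_j)\overline{(g_i-g_j)}.$$

Join each pair with $d(i,j)\le n+1$ by a shortest path. Each edge is used at most $C(n+1)^4$ times. Cauchy–Schwarz gives
$$|\langle D_nf,g\rangle|\le C(n+1)^5\theta^n\,\mathcal E(f)^{1/2}\mathcal E(g)^{1/2}.$$
Now sum over $n$. For the second estimate, use that $\langle D_nf,f\rangle$ is real and that $|\operatorname{Im}z^{-n}|\le n|z|^{-n-1}|\operatorname{Im}z|$. ∎

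The matching lower bound needs a geometric lemma.

**Lemma 7.** *For $f\in V$, we have $\|Af\|_*^2\ge c\,\mathcal E(f)$.*

*Proof.* Lift to the plane. Let $X_i$ be the closed set of points for which $O_i$ is a nearest scatterer. These Voronoi cells have bounded diameter and form a locally finite cover. Call $i\ne j$ *contiguous* if $X_i\cap X_j\ne\emptyset$.

If $i$ and $j$ are contiguous, there is a free open disc of radius at most $1/\kappa$ tangent to both scatterers. The chord between the tangency points has length at least $\kappa$, so it meets both boundaries at angles bounded away from zero. It also stays at distance at least $c$ from every other scatterer. Within $\kappa/2$ of its ends, this follows from the separation of scatterers. Elsewhere, the chord lies at depth at least $c$ inside the disc.

A uniform neighbourhood of this chord therefore consists of free flights, so $\mu(M_i\cap TM_j)\ge c$. On this set, $Af=f_j-(\Pi Pf)_i$. Thus, if $j$ and $k$ are both contiguous to $i$,
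$$|f_j-f_k|\le C\|Af\|_{L^1(M_i)}.\tag{13}$$

Covering a segment by cells shows that scatterers at bounded distance are joined by a chain of contiguous scatterers of bounded length. By Lebesgue's covering theorem, every square of a sufficiently large fixed size contains a point belonging to three cells. These three scatterers are pairwise contiguous. A detour through this triangle lets us make the length of the chain even.

Applying (13) along an even chain gives, for every edge $jk$ of our graph,
$$|f_j-f_k|\le C\sum_{d(i,j)\le C}\|Af\|_{L^1(M_i)}.$$
Square and sum over the edges. ∎

**Proposition 8.** *There is $t_0\in(0,1-\theta_1)$, depending only on $\kappa$, such that for $\big||z|-1\big|\le t_0$ and $f\in V$,*
$$\|f\|_2^2-\|\Theta(z)f\|_2^2\ge c\,\mathcal E(f).\tag{14}$$
*Consequently, for real $x$ with $|x-1|\le t_0$,*
$$c\,\mathcal E(f)\le\langle D(x)f,f\rangle\le C\,\mathcal E(f).\tag{15}$$

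*Proof.* The left side of (14) equals
$$\Phi(z)=2\operatorname{Re}\langle D(z)f,f\rangle-\|D(z)f\|_2^2 .$$
So (15) follows from (14) and Lemma 6.

If $\mathcal E(f)=0$, then $\Phi=0$. We may thus assume $\mathcal E(f)=1$. Lemma 6 gives $\|D(z)f\|_2+\|D'(z)f\|_2\le C$, and hence $|\nabla\Phi|\le C_0$ on $|z|\ge\theta_1$.

Let $z=(1+t)\zeta$ with $t>0$ and $|\zeta|=1$. Put $S=A/\zeta$ and
$$w=\sum_{n\ge1}z^{-n}A^nf .$$
The series converges in $L^2$. We have $w\in H^u$, $\Pi w=0$, and
$$P(f+w)=\Theta(z)f+zw.\tag{16}$$
Since $P$ is unitary, Pythagoras' theorem gives
$$\Phi(z)=(|z|^2-1)\|w\|_2^2\ge2t\|w\|_2^2.\tag{17}$$

We claim that $\|w\|_2^2\ge2C_0$ whenever $t$ is small enough in terms of $\kappa$. Suppose instead that $\|w\|_2^2<2C_0$. Applying $P^{-1}$ to (16), and using $P^{-1}w=A^*w$, gives
$$w-(1+t)S^*w=P^{-1}\Theta(z)f-f\in H^s.$$
Thus $\Delta_s(w-S^*w)\le Ct$. Since $S^*$ is a contraction preserving $H^s$, it follows that $\Delta_s(w-m_n(S^*)w)\le Cnt$.

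Choose $n\in[2^J,4^J]$ by applying Lemma 4 to $w$, and put $a=w-m_n(S)w$. Then
$$a\in H^u,\qquad\Pi a=0,\qquad\|a\|_2\le C,\qquad\Delta_s(a)\le C(4^Jt+J^{-1/2}).$$
Proposition 3 gives $\|a\|_*\le C\varepsilon+C_\varepsilon(4^Jt+J^{-1/2})$.

On the other hand, $(1-S)w=Sf-tw$, so
$$Sf=(1-S)a+tw+\frac{w-S^nw}{n}.$$
Lemma 7 now yields
$$c\le\|Af\|_*\le C\varepsilon+C_\varepsilon(4^Jt+J^{-1/2}).$$
This is false if we choose $\varepsilon$ small, then $J$ large, and then $t$ small. The claim follows.

Fix such a value $t=t_0<1-\theta_1$. By (17), $\Phi\ge4C_0t_0$ on the circle $|z|=1+t_0$. The gradient bound then gives $\Phi\ge2C_0t_0$ for $\big||z|-1\big|\le t_0$. ∎

## 6. Proof of Theorem A

Here $\dim V=N<\infty$. By (B2), the spectrum of $P$ lies in the closed unit disc. Let $\delta<t_0$ be small.

**Reality.** Let $z$ belong to the spectrum, with $|z|\ge1-\delta$. By (11), there is $f\in V$ with $\|f\|_2=1$ and $\Theta(z)f=zf$. By (14),
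$$\mathcal E(f)\le C(1-|z|^2)\le C\delta.$$
Since $1-z=\langle D(z)f,f\rangle$, Lemma 6 gives
$$|1-z|\le C\delta,\qquad|\operatorname{Im}z|\le C\delta|\operatorname{Im}z|,\qquad|\langle\Theta'(z)f,f\rangle|\le C\delta.\tag{18}$$
Fix $\delta$ so that $C\delta\le1/2$. Then $z$ is real and positive, so $z\in[1-\delta,1]$.

**Semisimplicity.** For real $x$ near $[1-\delta,1]$, the operators $\Theta(x)$ form an analytic self-adjoint family. By Rellich's theorem [Ka, Chapter II, §6], they have analytic eigenvalues $\vartheta_1(x),\dots,\vartheta_N(x)$ and analytic orthonormal eigenvectors $f^{(l)}(x)$. Moreover, $\vartheta_l'=\langle\Theta'f^{(l)},f^{(l)}\rangle$.

By (18), the function $g_l(x)=x-\vartheta_l(x)$ has derivative at least $1/2$ at each of its zeros in $[1-\delta,1]$. It therefore has at most one zero there, and that zero is simple. By (10) and (11), these zeros are exactly the spectrum of $P$ in $[1-\delta,1]$, and
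$$\dim\ker(\lambda-P)=\#\{l:g_l(\lambda)=0\}.$$
By (11), the resolvent of $P$ is meromorphic near each such $\lambda$ and is $O(|x-\lambda|^{-1})$ for real $x\to\lambda$. Its pole is therefore simple, so $\lambda$ is semisimple. This proves part 1.

**Counting.** By (15), $g_l(1)\ge0$. Hence $g_l$ has a zero in $[1-t,1]$ if and only if $g_l(1-t)\le0$. In other words, $n_P(t)$ is the number of eigenvalues of $D(1-t)$ that are at most $t$.

Let $n_{\mathcal E}$ be the eigenvalue counting function of the form $\mathcal E$ on $V$. By (15) and the min–max principle,
$$n_{\mathcal E}(t/C)\le n_P(t)\le n_{\mathcal E}(Ct).\tag{19}$$
It remains to compare the graph with the torus. This is a standard discretization argument (compare [Ma]).

Normalize the functions $\max(0,\kappa/4-\operatorname{dist}(\cdot,X_i))$ to obtain a $\Gamma$-equivariant partition of unity $(\chi_i)$ on the plane. It is uniformly Lipschitz, its supports have bounded diameter, and $\chi_i=1$ on $O_i$. For $f\in V$, the function $u=\sum f_i\chi_i$ on the torus satisfies
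$$\|u\|_{L^2}^2\ge c\|f\|_2^2,\qquad\|\nabla u\|_{L^2}^2\le C\mathcal E(f).$$
By min–max, $n_{\mathcal E}(t)\le n_\Gamma(Ct)$.

Conversely, given $u$ in the Sobolev space $H^1(\mathbb R^2/\Gamma)$, let $f_i$ be its mean on $O_i$. The Poincaré inequality on planar discs of a fixed large radius gives
$$\mathcal E(f)\le C\|\nabla u\|_{L^2}^2,\qquad\|u\|_{L^2}^2\le C\|f\|_2^2+C\|\nabla u\|_{L^2}^2 .$$
By min–max, $n_\Gamma(t)\le n_{\mathcal E}(Ct)$ for $t\le c$. Together with (19), this proves the two inequalities in part 2.

Finally, let $L_1\le L_2$ be the successive minima of $\Gamma$. Then $L\asymp L_2$ and $N\asymp L_1L_2$. The successive minima of $\Gamma^*$ are comparable to $1/L_2$ and $1/L_1$. Counting in a reduced basis gives
$$n_\Gamma(t)\asymp(1+L_1\sqrt t)(1+L_2\sqrt t)\asymp1+L\sqrt t+Nt.\qquad∎$$

## 7. Proof of Theorem B

Now let $\Gamma=\{0\}$. Fix $o\in I$, and let $z=1+t$ with $0<t\le t_0$. By (2), the series $(z-P)^{-1}=\sum_{n\ge0}z^{-n-1}P^n$ converges on $\mathcal B$. By (15),
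$$G=(z-\Theta(z))^{-1}=(t+D(z))^{-1}$$
is a bounded positive operator on $V$, and
$$\langle Gu,u\rangle=\sup_{f\ne0}\frac{|\langle f,u\rangle|^2}{t\|f\|_2^2+\langle D(z)f,f\rangle}.\tag{20}$$
Put $u_i=e_i/\mu(M_i)$, so that $\langle f,u_i\rangle=f_i$. Let $g(t)=\langle Gu_o,u_o\rangle$.

**The Green function diverges.** Mark a point in each scatterer, and let $s_i$ be the distance between the marked points of $O_i$ and $O_o$. For large $\ell$, take
$$f_i=\max\Big(0,\ 1-\frac{\log(1+s_i)}{\log \ell}\Big).$$
This function has finite support, and $f_o=1$. At most $C(1+s)^2$ scatterers have $s_i\le s$, so $\mathcal E(f)\le C/\log \ell$. By (15) and (20), $\liminf_{t\to0}g(t)\ge c\log \ell$. Hence $g(t)\to\infty$ as $t\to0$. From now on, take $t$ so small that $g(t)\ge1$.

**A local resolvent bound.** Since $|f_i-f_o|^2\le d(i,o)\mathcal E(f)$ for all $f\in V$, (15) and (20) give
$$\langle G(u_i-u_o),u_i-u_o\rangle\le Cd(i,o).$$
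Cauchy–Schwarz for the positive form $G$ then yields
$$|\langle Ge_j,e_i\rangle|\le Cg(t)\,(1+d(i,o))^{1/2}(1+d(j,o))^{1/2}.$$
The operator $A^n$ moves supports by at most $n$ edges. By Proposition 5, the blocks $\mathcal B_j\to\mathcal B_i$ of $R(z)$ and of $\Pi PR(z)$ therefore have norm at most $C\theta^{d(i,j)}$.

Define $Qh=e_o\,(z-P)^{-1}(e_oh)$. Formula (11) gives
$$\|Q\|\le C+C\sum_{i,j}\theta^{d(o,i)}|\langle Ge_j,e_i\rangle|\,\theta^{d(j,o)}\le Cg(t).\tag{21}$$

**A second moment argument.** On $M_o$, consider the discounted number of visits
$$Y=\sum_{n\ge0}z^{-n-1}e_o\circ T^n.$$
By (12), $\int_{M_o}Y\,d\mu=\langle Ge_o,e_o\rangle\ge cg(t)$. By (21),
$$\int_{M_o}Y^2\,d\mu\le2\sum_{j,k\ge0}z^{-j-k-2}\int e_oP^k(e_oP^je_o)\,d\mu=2\int Q^2e_o\,d\mu\le Cg(t)^2 .$$
The Paley–Zygmund inequality gives $\mu\{x\in M_o:Y(x)\ge cg(t)\}\ge c$. The total number of visits is at least $Y$, and $g(t)\to\infty$. Hence the set $F^+\subset M_o$ of points with infinitely many forward returns to $M_o$ has positive measure.

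**From positive measure to full measure.** Define $F^-\subset M_o$ in the same way, using backward returns. The first-return map sends $F^+$ injectively into itself and preserves its finite measure. It is therefore onto modulo null sets, which shows that $F^+\subset F^-$ modulo null sets. By symmetry, the two sets coincide modulo null sets.

The set $F^+$ is a union of stable manifolds, and $F^-$ is a union of unstable manifolds. Thus $\mathbf 1_{F^+}\in H^s\cap H^u$, which equals $V$ by Proposition 3. Hence $F^+$ has full measure in $M_o$.

Since $o$ was arbitrary, almost every orbit returns infinitely often to its initial scatterer. Poincaré recurrence for the first-return maps shows that $T$ is conservative. ∎
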